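\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\title{Linear response away from equilibrium for typical periodic Lorentz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chernov, Eyink, Lebowitz and Sinai \cite{CELS93} proved that the steady current of the thermostatted periodic Lorentz gas is differentiable at zero electric field. Differentiability at a non-zero field, where the steady state is singular, has remained open. We prove that, for almost every finite horizon table in the sense of prevalence, the steady state is a $\mathcal{C}^{1+\alpha}$ function of the field and of the geometry on a whole neighbourhood of equilibrium. The conductivity and diffusion matrices are also $\mathcal{C}^{1+\alpha}$. We split the response into a regular contribution and a contribution carried by grazing trajectories. The first converges for every table. The second is controlled by a concentration inequality for the fine details of the shape of the scatterers.
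\end{abstract}

\section{Introduction}

A dynamical system has \emph{linear response} when its long-time averages are differentiable with respect to its parameters. Ruelle \cite{Rue97} proved this property for smooth uniformly hyperbolic systems. The derivative can then be evaluated by algorithms such as space-split sensitivity (S3), whose convergence was established by Chandramoorthy and J\'ez\'equel \cite{CJ22}.

A main motivation for this theory is nonequilibrium statistical mechanics, where such derivatives are transport coefficients. But the mechanical models of that subject involve collisions. Their dynamics is discontinuous, so Ruelle's theorem does not apply, and milder singularities already destroy linear response for interval maps \cite{BS08}. For the basic model, the periodic Lorentz gas in an electric field, differentiability was known only at zero field, where the invariant measure is smooth. We prove that, for almost every shape of the scatterers, it holds at every small field, and we give a formula for the derivative.

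We describe the model and earlier work in \S\ref{sec:model}. The main result, Theorem \ref{thm:main}, is stated in \S\ref{sec:result}.

\subsection{The Lorentz gas in an electric field}\label{sec:model}

Fix integers $N\ge1$ and $s\ge4$. Let $\Gamma$ be the disjoint union of $N$ copies of $\R/2\pi\Z$, and write $\nn(\theta)=(\cos\theta,\sin\theta)$. A function $p\in\mathcal{C}^s(\Gamma)$ with $R:=p+p''>0$ is the support function of $N$ convex bodies. The boundary point with outer normal $\nn(\theta)$ is $\gamma(\theta)=p(\theta)\nn(\theta)+p'(\theta)\nn'(\theta)$, and $R(\theta)$ is the radius of curvature there. The \emph{scatterers} are the $\Z^2$-translates of these bodies. We call $p$ a \emph{table} if the scatterers are pairwise disjoint and every straight line meets the interior of one of them (finite horizon). Tables form an open subset of $\mathcal{C}^s(\Gamma)$.

A particle of unit speed is reflected elastically by the scatterers. Between collisions, it is driven by a field $E\in\R^2$ and a Gaussian thermostat:
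\[
\dot q=v,\qquad \dot v=E-(E\cdot v)v .
\]
The collision space is $M=\Gamma\times[-\pi/2,\pi/2]$, where $x=(\theta,\varphi)$ stands for a particle leaving $\gamma(\theta)$ with velocity $\nn(\theta+\varphi)$. We write $T$ for the collision map, and $\tau(x)$ and $\Delta(x)\in\R^2$ for the duration and displacement of the flight starting at $x$. The Liouville probability measure is
\[
\dd\nu=Z^{-1}R(\theta)\cos\varphi\,\dd\theta\,\dd\varphi .
\]
It is invariant when $E=0$. For every $E$, the involution $\iota(\theta,\varphi)=(\theta,-\varphi)$ conjugates $T$ to $T^{-1}$.

\begin{thm}[\cite{CELS93,Che01,Che08}]\label{thm:ohm}
Let $p$ be a table. For small $E$, the map $T$ has a unique SRB measure $\mu$, which is the weak limit of $T^n_*\nu$. Let $\hat\mu$ be the corresponding steady state of the flow. The current $J=\int v\,\dd\hat\mu$ satisfies $J=\frac12DE+o(|E|)$, where $D$ is the diffusion matrix at zero field.
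\end{thm}

Much less is known at $E\neq0$. Demers and Zhang \cite{DZ13} proved that $\mu$ is H\"older continuous with respect to the field and the table. Bonetto, Daems and Lebowitz \cite{BDL00} observed numerically that the derivative of the current is very irregular, possibly discontinuous, and gave heuristic arguments against differentiability. A related question arises at equilibrium. Chernov and Dolgopyat \cite{CD09} proved that $D$ has modulus of continuity $|t\log|t||$ when a scatterer is moved by $t$, and to our knowledge the logarithm has not been removed.

For piecewise hyperbolic maps, Wormell \cite{Wor22a,Wor22b} isolated the obstruction. One needs the conditional measure of $\mu$ on the singular set to equidistribute under the dynamics. This \emph{conditional mixing} is conjectural outside special examples. Linear response has recently been obtained for some cusp maps \cite{BG24}, for discontinuous perturbations of smooth maps \cite{Can24}, and for the opening of a small hole in an equilibrium billiard \cite{Can26}. These results do not cover a billiard in a nonequilibrium steady state.

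\subsection{The response formula}\label{sec:result}

We let the geometry vary together with the field. Fix $u_1,\dots,u_d\in\mathcal{C}^s(\Gamma)$, with $d\geq0$. They may for instance translate or inflate a scatterer. To $\lambda=(E,t)\in\R^2\times\R^d$ we associate the field $E$ and the table $p+\sum t_iu_i$, hence $T_\lambda$, $\nu_\lambda$ and $\mu_\lambda$. We often omit the index $\lambda$.

An \emph{observable} is a function $f(x)=F(q,q',\lambda)$, where $q,q'$ are the endpoints of the flight starting at $x$, and $F$ is smooth and invariant under simultaneous integer translations of $q$ and $q'$. Examples are $\tau$, the components of $\Delta$, and the integral along the flight of a smooth periodic function of $(q,v)$. For two observables, put
\[
K_n[g,f](\lambda)=\int\big(g-\nu(g)\big)\,f\circ T^n\,\dd\nu .
\]

We now define ``almost every table''. Choose a smooth $\zeta:\R\to[0,1]$, supported in $[-1,4]$, equal to $1$ near $[0,1]$, and with $\zeta''\ne0$ on $[2,3]$. For each dyadic arc $I=[a,a+|I|]$ of $\Gamma$, of length $2\pi2^{-j}$ with $j\ge3$, put $\zeta_I(\theta)=\zeta((\theta-a)/|I|)$. Let $\PP$ be the law of
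\begin{equation}\label{eq:omega}
\omega=\sum_I\epsilon_I\,|I|^{s+1}\zeta_I ,
\end{equation}
where the $\epsilon_I$ are independent and uniform on $[0,1]$. This is a compactly supported measure on $\mathcal{C}^s(\Gamma)$. A property holds for \emph{almost every table} if, for every $p_0\in\mathcal{C}^s(\Gamma)$, the probability that $p_0+\omega$ is a table without that property is zero. The property is then prevalent in the sense of \cite{HSY92}. In particular it holds on a $\mathcal{C}^s$-dense set of tables.

\begin{thm}\label{thm:main}
For almost every table, there are $\alpha>0$ and a ball $\Lambda$ centred at $0$ in $\R^{2+d}$ such that, for all observables $f$ and $g$,
\begin{equation}\label{eq:main}
\|K_n[g,f]\|_{\mathcal{C}^{1+\alpha}(\Lambda)}=O(e^{-\alpha n}).
\end{equation}
Moreover $\lambda\mapsto\mu_\lambda(f)$ is $\mathcal{C}^{1+\alpha}$ on $\Lambda$, and
\begin{equation}\label{eq:response}
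\partial_\lambda\,\mu_\lambda(f)=\lim_{n\to\infty}\partial_\lambda\int f\circ T_\lambda^n\,\dd\nu_\lambda ,
\end{equation}
with exponential convergence, uniformly on $\Lambda$.
\end{thm}

The derivative on the right of \eqref{eq:response} is computed in Proposition \ref{prop:formula}. For the flow, we obtain the following statement.

\begin{thm}\label{thm:transport}
For almost every table, with $\alpha$ and $\Lambda$ as above:
\begin{enumerate}[label=(\roman*)]
\item $\lambda\mapsto\hat\mu_\lambda(A)$ is $\mathcal{C}^{1+\alpha}$ on $\Lambda$ for every smooth periodic function $A(q,v)$;
\item $J(\lambda)=\sigma(\lambda)E$ for a matrix $\sigma$ of class $\mathcal{C}^{1+\alpha}$ on $\Lambda$, so that $J(E,0)=\frac12DE+Q(E)+O(|E|^{2+\alpha})$ with $Q$ quadratic;
\item the zero-field diffusion matrix is a $\mathcal{C}^{1+\alpha}$ function of $t$ near $0$.
\end{enumerate}
\end{thm}

The proof has four steps.

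\textbf{Step 1:} Differentiate a correlation at time $n$ along the orbits that keep their first and last collision coordinates. These orbits move at bounded speed, even near grazing collisions. The derivative is the sum of a \emph{regular contribution}, which is an integral over $M$, and a \emph{grazing contribution}, which is an integral over the trajectories tangent to a scatterer.

\textbf{Step 2:} Show that the regular contribution is exponentially small. This holds for every table.

\textbf{Step 3:} Average the grazing contribution over the coefficients of one small scale in \eqref{eq:omega}. This spreads the curve of tangent trajectories over a thin open set, to which Step 2 applies.

\textbf{Step 4:} Show that each of these coefficients has little influence, because few tangent trajectories meet its bump. The grazing contribution is then close to its mean, except with doubly exponentially small probability. This is enough to treat all parameters simultaneously.

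\begin{remark}
In S3, the perturbation is split into a coboundary and an unstable vector field \cite{CJ22}. Our regular contribution plays the role of these two terms, and the grazing contribution has no smooth counterpart. Shadowing arguments for linear response appear in \cite{Dol04}, and for billiards, with boundary terms at the singularities, in \cite{CD09}. The determinant in \eqref{eq:W} is of the classical kind found in \cite{MM83}. The use of many-parameter perturbations to exclude resonances is in the spirit of \cite{Tsu01}. Steps 3 and 4 are the new ingredient. They provide, for typical tables, the form of conditional mixing that is needed here.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} does not decide the case of a prescribed table, such as one made of discs. The ball $\Lambda$ and the exponent $\alpha$ depend on the table and on $s$, and we do not try to optimize them.
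\end{remark}

The paper is organized as follows. In \S\ref{sec:estimates} we collect estimates on the collision map. Step 1 is carried out in \S\ref{sec:decomposition}, Step 2 in \S\ref{sec:regular}, and Steps 3 and 4 in \S\ref{sec:grazing}. We prove Theorem \ref{thm:main} in \S\ref{sec:convergence} and Theorem \ref{thm:transport} in \S\ref{sec:transport}.

\section{Estimates on the collision map}\label{sec:estimates}

In this section we describe a single flight, recall the results that we use from the theory of dispersing billiards, and prove a stability estimate.

We work with tables in a small ball $\cN\subset\mathcal{C}^s(\Gamma)$ around a table $p_*$, and with small fields. The constants $C,c>0$ and $\kappa\in(0,1)$ are uniform in this range and may change from line to line. Observables are normalized by $\|F\|_{\mathcal{C}^2}\le1$. We put $\delta=\sup|E|\cdot\sup\tau$. Shrinking $\Lambda$ makes $\delta$ as small as we like without affecting the other constants, and we do so finitely many times.

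Two distinct points at bounded distance are joined by a unique nearly straight trajectory, which depends smoothly on the points and on $E$. Take them on two different scatterers, with coordinates $\theta$ and $\theta'$. Let $\varphi^+$ be the angle at which the trajectory leaves the first scatterer. Let $\varphi^-$ be the angle at which it would leave the second one after reflection. Put $y=\cos\varphi^+$ and $y'=\cos\varphi^-$. The angles are $\mathcal{C}^3$ functions of $(\theta,\theta',\lambda)$, and for fixed $\lambda$
\begin{equation}\label{eq:flight}
\dd\varphi^+=-A^+\dd\theta-y'B^+\dd\theta',\qquad \dd\varphi^-=yB^-\dd\theta+A^-\dd\theta' .
\end{equation}
When $E=0$, a direct computation gives $B^+=R(\theta')/\tau$, $B^-=R(\theta)/\tau$, $A^+=1+yB^-$ and $A^-=1+y'B^+$. When $E\ne0$, the factors $y'$ and $y$ are still present in \eqref{eq:flight}, because sliding one endpoint along the trajectory does not change the direction at the other endpoint. The four coefficients change by $O(|E|)$. Hence, for actual flights,
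\begin{equation}\label{eq:coeff}
C^{-1}\le B^\pm\le C,\qquad \tfrac12+yB^-\le A^+\le C,\qquad \tfrac12+y'B^+\le A^-\le C .
\end{equation}

Call a tangent vector to $M$ \emph{increasing} if $\dd\theta\,\dd\varphi\ge0$. Its image by $T$ satisfies $|\dd\theta'|=(A^+|\dd\theta|+|\dd\varphi|)/(y'B^+)$, and by \eqref{eq:coeff} it has slope between $\frac12$ and $C$. So $T$ maps increasing vectors to increasing vectors, and multiplies their length by a factor comparable to $1/y'$. The discontinuity set $\iota T(\partial M)$ consists of a bounded number of decreasing curves \cite{CM06,Che01}. Therefore a horizontal circle in $M$, such as a component of $\partial M$, splits into at most $C^m$ intervals on which $T^m$ is smooth. Their images have bounded length.

The divergence of the flow is $-E\cdot v$, so in the plane it preserves $e^{E\cdot q}$ times the Liouville volume. Taking fluxes through the scatterers gives
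\begin{equation}\label{eq:quasi}
\int f\circ T\,e^{-E\cdot\Delta}\,\dd\nu=\int f\,\dd\nu,\qquad\text{hence}\qquad T^n_*\nu\le e^{\delta n}\nu .
\end{equation}
The observable $g_*=1-e^{-E\cdot\Delta}$ thus satisfies $\nu(g_*)=0$, and we recover the Kawasaki identity of \cite{CELS93}:
\begin{equation}\label{eq:kawasaki}
\int f\circ T^n\,\dd\nu=\nu(f)+\sum_{j=1}^nK_j[g_*,f].
\end{equation}

We also need coordinates for nearly tangent flights. Fix a small $h_0>0$, less than the gaps between scatterers. Suppose that a flight passes at distance $h<h_0$ from a scatterer other than the two at its ends. The closest approach occurs at an interior point $q^*=\gamma(\theta)+h\nn(\theta)$ of the flight, with velocity $\pm\nn'(\theta)$. We record it by $h$ and by $\xi=(\theta,\pm\pi/2)\in\partial M$. Both are $\mathcal{C}^2$ functions of the endpoints and of $\lambda$, and they extend through $h=0$. Suppose that this is flight number $k$ of an orbit that starts at $x_0$, from the point $q_0$. Comparing fluxes, we get
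\begin{equation}\label{eq:flux}
\dd\nu(x_0)=Z^{-1}w\,\dd\theta\,\dd h,\qquad w=e^{E\cdot(q^*-q_0)}\big(1+(R(\theta)+h)\,E\cdot\nn(\theta)\big)\le Ce^{\delta k}.
\end{equation}

The next proposition contains the deep results that we use. Here $\|\cdot\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\begin{prop}[\cite{Che01,Che08,DZ13,DZ14}]\label{prop:known}
The following hold uniformly on $\cN$, for small fields.
\begin{enumerate}[label=(\roman*)]
\item $T^m$ expands increasing vectors by a factor at least $c\kappa^{-m}$.
\item Let $X\subset\partial M$ and $m\ge1$. If $T^mX$ meets each smooth component of $T^m(\partial M)$ in a set of length at most $\eta$, then $X$ has length at most $C\eta^{2/3}$.
\item For Lipschitz functions $g,\psi,f$ on $M$ and $k,l\ge0$,
\[
\Big|\int g\;\psi\circ T^k\,f\circ T^{k+l}\,\dd\nu\Big|\le C\|\psi\|_{\Lip}\big(|\nu(g)|+\kappa^k\|g\|_{\Lip}\big)\big(|\mu(f)|+\kappa^l\|f\|_{\Lip}\big).
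\]
\end{enumerate}
\end{prop}

Let us explain how these statements follow from the references. The paper \cite{DZ13} places deformations of the scatterers and small forces in one class of maps, with uniform constants. Point (i) is uniform hyperbolicity.

For (ii), the growth lemma \cite[\S3]{DZ13}, with time reversed, says that the maximal inverse Jacobians of the homogeneous components of the image of a homogeneous unstable curve have a bounded sum. Apply it to the parts of $T(\partial M)$ in the $j$th homogeneity strip, whose length is $O(j^{-3})$. This bounds the length of $X$ by $C\sum_j\min(\eta,j^{-3})\le C\eta^{2/3}$.

For (iii), the transfer operators have a uniform spectral gap on a Banach space that contains the Lipschitz densities and pairs continuously with Lipschitz functions \cite{DZ13}. Multiplication by $\psi$ is bounded on this space \cite[\S5]{DZ14}. One uses the gap once before and once after this multiplication.

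Write $x_j=T^jx=(\theta_j,\varphi_j)$ and $y_j=\cos\varphi_j$. Say that $x$ is \emph{$(m,\eta)$-safe} if $y_1\cdots y_m\ge\eta$, and if each of the first $m$ flights stays at distance at least $\eta$ from all scatterers but the two at its ends.

\begin{lemma}\label{lem:safe}
On each horizontal circle, the points that are not $(m,\eta)$-safe form a set of length at most $C^m\eta$. Suppose that $x$ is $(m,\eta)$-safe, and that $x$, $E$ and the table (in the $\mathcal{C}^2$ norm) are changed by $\varsigma\le C^{-m}\eta^3$. Then the first $m$ collisions occur on the same scatterers and move by at most $C^m\varsigma/\eta$.
\end{lemma}

\begin{proof}
Let $L$ be a horizontal circle. The integral of $(y_1\cdots y_m)^{-1}$ over $L$ is at most $C^m$ times the length of $T^mL$, hence at most $C^m$. Markov's inequality deals with the first condition.

For the second one, apply the expansion estimate above with a segment normal to the flight in place of the second scatterer. It shows that, where $h<h_0$, the derivative of $h$ along unit increasing vectors is bounded away from zero. On an increasing curve where $T$ is smooth, the set $\{h<\eta\}$ therefore consists of at most two intervals, of length $O(\eta)$. There are at most $C^m$ such curves to consider, and pulling back to $L$ multiplies lengths by at most $C^m$.

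Now consider one flight of a safe orbit. Its prolongation enters the target scatterer to a depth at least $cy'^2\ge c\eta^2$. After a change of size $\varsigma'\le c\eta^2$, it still hits this scatterer first, and the collision moves by at most $C\varsigma'/y'$. By induction, the $j$th collision moves by at most $C^j\varsigma/(y_1\cdots y_j)$.
\end{proof}

In particular, the points that are not safe have $\nu$-measure at most $C^m\eta$.

\section{Decomposition of the response}\label{sec:decomposition}

This section is devoted to Step 1. We differentiate
\[
S_n[g,f](\lambda)=\int g_0f_n\,\dd\nu,\qquad g_0=g,\quad f_n=f\circ T^n ,
\]
with respect to one component of $\lambda$. We write $\partial$ for this derivative. The integrand involves the collisions $0,\dots,n+1$ and the flights $0,\dots,n$. Call such an orbit \emph{regular} if all $y_j$ are positive and no flight is tangent to a third scatterer.

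Once the scatterers are given, the law of reflection reads
\[
\Phi_j:=\varphi^-(\theta_{j-1},\theta_j)-\varphi^+(\theta_j,\theta_{j+1})=0,\qquad 1\le j\le n .
\]
By \eqref{eq:flight}, the matrix $H=(\partial\Phi_i/\partial\theta_j)_{1\le i,j\le n}$ is tridiagonal. Indexing the coefficients by the flights, we have
\[
H_{jj}=A^-_{j-1}+A^+_j,\qquad H_{j-1,j}=y_jB^+_{j-1},\qquad H_{j+1,j}=y_jB^-_j .
\]
By \eqref{eq:coeff}, the entries are bounded and
\begin{equation}\label{eq:dominant}
H_{jj}\ge1+H_{j-1,j}+H_{j+1,j}.
\end{equation}
So $H$ is invertible, and $(\theta_0,\theta_{n+1},\lambda)$ are local coordinates on the set of regular orbits. Cramer's rule for the corner entry of $H^{-1}$ gives $|\partial\varphi_0/\partial\theta_{n+1}|=(\det H)^{-1}\prod_{j=0}^ny_{j+1}B^+_j$. Thus
\begin{equation}\label{eq:W}
\dd\nu=W\,\dd\theta_0\,\dd\theta_{n+1},\qquad W=\frac{R(\theta_0)}{Z\det H}\prod_{j=0}^{n+1}y_j\prod_{j=0}^nB^+_j .
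\end{equation}

From now on, a dot denotes the derivative in $\lambda$ with $\theta_0$ and $\theta_{n+1}$ fixed. Hence $\dot\theta_0=\dot\theta_{n+1}=0$ and $(\dot\theta_j)_{1\le j\le n}=-H^{-1}\partial\Phi$. We have
\begin{equation}\label{eq:logW}
\frac{\dot W}W=\partial\log\frac{R(\theta_0)}Z+\sum_{j=0}^{n+1}\frac{\dot y_j}{y_j}+\sum_{j=0}^n\frac{\dot B^+_j}{B^+_j}-\sum_{j=1}^n(\dot HH^{-1})_{jj}.
\end{equation}
The \emph{regular contribution} is
\[
\cR_n[g,f]=\int\Big(\dot g_0f_n+g_0\dot f_n+g_0f_n\frac{\dot W}W\Big)\dd\nu .
\]

For $\xi\in\partial M$, consider the trajectory that touches a scatterer at $\xi$. We do not count this contact as a collision, and we number the collisions so that it occurs during flight $k$. For all but finitely many $\xi$, the collisions $0,\dots,n+1$ are not grazing and there is no other tangency between them. The \emph{grazing contribution} at time $k$ is
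\begin{equation}\label{eq:G}
\cG_{n,k}[g,f]=Z^{-1}\int_{\partial M}g_0f_n\,\dot h\,w\,\dd\theta ,
\end{equation}
where $h$ is the signed distance from flight $k$ to the touched scatterer, and $w$ is given by \eqref{eq:flux} at $h=0$.

\begin{prop}\label{prop:formula}
For every table in $\cN$, the function $S_n[g,f]$ is $\mathcal{C}^1$, and its derivative $\partial S_n[g,f]$ is
\[
\cD_n[g,f]:=\cR_n[g,f]+\sum_{k=0}^n\cG_{n,k}[g,f].
\]
Moreover $|\cD_n|\le C(n+1)e^{\delta n}$ and $|\cD_n(\lambda)-\cD_n(\lambda')|\le C^{n+1}|\lambda-\lambda'|^c$.
\end{prop}

To prove this, we need to know how the dotted quantities depend on the orbit. Call a function $\Psi$ of the orbit \emph{quasi-local at time $k$} if, for each $m\geq1$, there is a function $\Psi^m$ of the scatterers and coordinates $\theta_j$ with $|j-k|\le m$ such that
\[
|\Psi|+|\Psi^m|\le C,\qquad|\Psi-\Psi^m|\le C\kappa^m,
\]
and such that $\Psi^m$ is $C^m$-Lipschitz in these coordinates when the scatterers are fixed.

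\begin{lemma}\label{lem:local}
The functions $\dot\theta_k$, $\dot y_k$, $\dot B^+_k/B^+_k$ and $(\dot HH^{-1})_{kk}$ are quasi-local at time $k$. So is the dotted derivative of any function of $(\theta_k,\theta_{k+1},\lambda)$ that is bounded in $\mathcal{C}^2$. For fixed scatterers, all these functions are $C^{n+1}$-Lipschitz in $(\theta_0,\dots,\theta_{n+1},\lambda)$.
\end{lemma}

\begin{proof}
Write $H=(\mathrm{Id}-P)H_0$, with $H_0$ the diagonal part of $H$. By \eqref{eq:dominant}, the absolute values in each column of $P$ have sum at most $\kappa<1$. Therefore
\[
H^{-1}=H_0^{-1}\sum_{i\ge0}P^i .
\]
The entry $(P^i)_{kl}$ is bounded by $\kappa^i$ and vanishes for $|k-l|>i$. It is a $C^{i+1}$-Lipschitz function of the $\theta_j$ with $|j-k|\le i+1$. The entries of $\partial\Phi$ are bounded Lipschitz functions of three consecutive coordinates. Truncating the series shows that $\dot\theta_k$ and $(H^{-1})_{kl}$, for $|k-l|\le1$, are quasi-local at time $k$.

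The other functions are polynomials in finitely many such quantities, at times within $2$ of $k$. The coefficients of these polynomials are bounded Lipschitz functions of nearby coordinates, since $s\ge4$. The last assertion follows from the same expressions and the boundedness of $H^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:formula}]
By \eqref{eq:quasi},
\begin{equation}\label{eq:cos}
\nu(y_j<\eta)\le Ce^{\delta n}\eta^2,\qquad\|1/y_j\|_{L^{3/2}(\nu)}\le Ce^{\delta n}.
\end{equation}
Together with Lemma \ref{lem:local} and \eqref{eq:flux}, this gives the bound on $|\cD_n|$.

For the H\"older bound, put $\eta=|\lambda-\lambda'|^{1/8}$. We may assume that $\eta\le C^{-n-1}$. In $\cR_n$, compare the two integrands at the same point $x_0$. If $x_0$ is $(n+1,\eta)$-safe for $\lambda$, they differ by at most $C^{n+1}\eta^{-3}|\lambda-\lambda'|$, by Lemmas \ref{lem:safe} and \ref{lem:local}. The factor $1/y_0$ is harmless here, as it is cancelled by the density of $\nu$. The other points contribute at most $C^{n+1}\eta^{1/3}$, by \eqref{eq:cos} and H\"older's inequality. In $\cG_{n,k}$, the integrand is bounded by $Ce^{\delta n}$. We argue in the same way at fixed $\xi$, applying Lemma \ref{lem:safe} to $\xi$ for the future and to $\iota\xi$ for the past.

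It remains to identify the derivative. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eta$, put
\[
U_\eta=g_0f_n\prod_{j=0}^{n+1}\chi(y_j/\eta)\prod_{k=0}^n\prod_a\chi(h_{k,a}/\eta).
\]
Here $a$ runs over the scatterers other than the two at the ends of flight $k$, and $h_{k,a}$ is the distance from this flight to $a$. The function $U_\eta$ is $\mathcal{C}^1$. Locally in $\lambda$, its support is compact in the set of regular orbits. A partition of unity and \eqref{eq:W} give
\[
\partial\int U_\eta\,\dd\nu=\int\big(\dot U_\eta+U_\eta\dot W/W\big)\dd\nu .
\]

Let $\eta\to0$. The terms in which no cutoff is differentiated converge to $\cR_n$. A term containing $\eta^{-1}\chi'(y_j/\eta)\dot y_j$ is $O(e^{\delta n}\eta)$, by \eqref{eq:cos}. In the terms containing $\eta^{-1}\chi'(h_{k,a}/\eta)\dot h_{k,a}$, use the coordinates \eqref{eq:flux}. For all but finitely many $\xi$, the other cutoffs equal $1$ for small $\eta$, and the integrand is continuous as $h\to0^+$. Since $\int\chi'=1$, these terms converge to $\cG_{n,k}$.

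All these convergences are bounded locally uniformly in $\lambda$, and $\int U_\eta\,\dd\nu\to S_n$. So the increments of $S_n$ in the chosen direction are integrals of the continuous function $\cD_n$.
\end{proof}

\section{Regular contribution}\label{sec:regular}

We turn to Step 2. Put $\bar g=g-\nu(g)$ and $\bar f=f-\mu(f)$. In expressions such as $\cR_n[\bar g,\bar f]$, the subtracted means are treated as constants and are not differentiated. The second estimate below is the one that we need in Step 3.

\begin{prop}\label{prop:regular}
There is $c_1>0$ such that, if $\delta$ is small, then for every table in $\cN$:
\begin{enumerate}[label=(\roman*)]
\item $|\cR_n[\bar g,\bar f]|\le Ce^{-c_1n}$;
\item for every arc $I\subset\Gamma$, every $\eta<h_0/2$ and $0\le k\le n$, in the coordinates \eqref{eq:flux},
\[
\Big|\int_{I\times\{\pm\pi/2\}}\int_0^\eta\bar g_0\bar f_n\,\dot h\,w\,\dd h\,\dd\theta\Big|\le Ce^{-c_1n}.
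\]
\end{enumerate}
\end{prop}

The proof reduces to Proposition \ref{prop:known}(iii) by an approximation argument.

\begin{lemma}\label{lem:approx}
Let $\psi(x)$ be a function of the scatterers and coordinates of the collisions $0,\dots,2m$. Suppose that it is bounded by $C^m$, and $C^m$-Lipschitz in the coordinates when the scatterers are fixed. Then there is $\psi'$ on $M$ with
\[
\|\psi'\|_\infty\le\|\psi\|_\infty,\qquad\|\psi'\|_{\Lip}\le C'^m,\qquad\|\psi-\psi'\|_{L^1(\nu)}\le2^{-m},
\]
where $C'$ does not depend on $m$.
\end{lemma}

\begin{proof}
Take $\eta=C_1^{-m}$ with $C_1$ large. By Lemma \ref{lem:safe}, the restriction of $\psi$ to the $(2m,\eta)$-safe points has Lipschitz constant at most $C^m\eta^{-3}$. Extend it to $M$ with the same Lipschitz constant and supremum. The extension differs from $\psi$ on a set of measure at most $C^m\eta$.
\end{proof}

This lemma applies to observables, for every $m\geq 1$.

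\begin{lemma}\label{lem:means}
There is $c_0>0$ such that, if $\delta$ is small,
\[
|K_n[g,f]|\le Ce^{-c_0n},\qquad|\nu(f\circ T^n)-\mu(f)|\le Ce^{-c_0n}.
\]
If $\lambda$ and the table (in the $\mathcal{C}^2$ norm) change by $\varsigma$, then $\nu(f)$ and $\mu(f)$ change by at most $C\varsigma^c$.
\end{lemma}

\begin{proof}
Approximate $f$ and $g$ by Lemma \ref{lem:approx}. By \eqref{eq:quasi} and Proposition \ref{prop:known}(iii),
\[
|K_n|\le Ce^{\delta n}2^{-m}+C^m\kappa^n .
\]
Taking $m$ to be a small multiple of $n$ gives the first bound.

By \eqref{eq:kawasaki}, the sequence $\nu(f\circ T^n)$ then converges exponentially fast. Its limit is $\mu(f)$, because $T^n_*\nu\to\mu$ and the SRB measure gives no mass to the discontinuity set of $f$.

Lemma \ref{lem:safe} with $\eta=\varsigma^{1/4}$ shows that $\nu(f\circ T^n)$ changes by at most $C^{n+1}\varsigma^{1/4}$. We conclude by taking $n=0$ for $\nu(f)$, and $n$ a small multiple of $\log(1/\varsigma)$ for $\mu(f)$.
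\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Let $m=\lfloor\beta n\rfloor$, with $\beta>0$ small. For $0\le k\le n$, put $k'=\max(k-m,0)$. Suppose that a function $\Psi$ of the orbit satisfies
\begin{equation}\label{eq:tame}
\|\Psi-\psi\circ T^{k'}\|_{L^1(\nu)}\le Ce^{\delta n}\kappa^m\quad\text{for some $\psi$ with}\quad\|\psi\|_{\Lip}\le C^m .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\Big|\int\bar g_0\,\Psi\,\bar f_n\,\dd\nu\Big|\le Ce^{-cn}.
\end{equation}

First replace $\Psi$ by $\psi\circ T^{k'}$. Next fix an integer $\ell$ with $C^m2^{-\ell m}\le2^{-m}$, where $C$ is the constant in \eqref{eq:tame}. Let $g'$ and $f'$ be the approximations of $\bar g$ and $\bar f$ given by Lemma \ref{lem:approx}, with $\ell m$ in place of $m$. Then $|\nu(g')|\le2^{-\ell m}$. By Proposition \ref{prop:known}(iii), \eqref{eq:quasi} and Lemma \ref{lem:means}, for small $\beta$,
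\[
|\mu(f')|\le|\nu(\bar f\circ T^n)|+e^{\delta n}2^{-\ell m}+C^{\ell m}\kappa^n\le Ce^{\delta n}2^{-\ell m}.
\]
So replacing $\bar g$ and $\bar f$ by $g'-\nu(g')$ and $f'-\mu(f')$ costs at most $Ce^{\delta n}2^{-m}$. By Proposition \ref{prop:known}(iii), the resulting integral is at most $C^{(2\ell+1)m}\kappa^n$. Choosing first $\beta$ and then $\delta$ small proves \eqref{eq:claim}. The same proof allows us to omit the factor $\bar g_0$ when $k=0$, and the factor $\bar f_n$ when $k=n$.

We now check \eqref{eq:tame} for the functions that occur. If $\Psi$ is quasi-local at time $k$, regard $\Psi^m$ as a function of $x_{k'}$, and use Lemma \ref{lem:approx} and \eqref{eq:quasi}. For $\Psi=\dot y_j/y_j$, take $k=\min(j,n)$ and first replace the denominator by $\max(y_j,\kappa^m)$. By \eqref{eq:quasi}, this costs $Ce^{\delta n}\kappa^m$ in $L^1(\nu)$. We then truncate the numerator and proceed as before. By Lemma \ref{lem:local}, this covers $\dot g_0$, $\dot f_n$ and the $O(n)$ terms of \eqref{eq:logW}, which proves (i).

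By \eqref{eq:flux}, the integral in (ii) is $Z\int\bar g_0\Psi\bar f_n\,\dd\nu$. Here $\Psi$ is the sum, over the boundedly many scatterers near flight $k$, of $\dot h$ times the indicator of $\{\theta\in I,\ 0<h<\eta\}$. Replace this indicator by a $\kappa^{-m}$-Lipschitz function that vanishes outside the box and equals $1$ at points of the box at distance more than $\kappa^m$ from its boundary. By \eqref{eq:flux}, this costs $Ce^{\delta n}\kappa^m$, uniformly in $I$ and $\eta$. Lemmas \ref{lem:local} and \ref{lem:approx} then give \eqref{eq:tame}, and (ii) follows.
\end{proof}

\section{Grazing contribution}\label{sec:grazing}

The integral \eqref{eq:G} is taken along a curve on which both the past and the future oscillate rapidly. Proposition \ref{prop:known} does not prevent these oscillations from being correlated. We show here that, with overwhelming probability, the integral is nevertheless small.

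We first exclude a degeneracy. Fix a sequence of scatterers $a_0,\dots,a_m$, with $m\ge1$ and $a_{j+1}\ne a_j$, and one of the two orientations. Launch a trajectory tangentially from the point $\theta$ of $a_0$, and reflect it successively on $a_1,\dots,a_m$, ignoring all other scatterers. On the open set where these reflections exist and are not grazing, let $\Theta(\theta)$ be the coordinate of the last one. The function $\Theta$ is $\mathcal{C}^3$. Call a table \emph{non-degenerate} if, for $E=0$, no such function has a point at which $|\Theta'|=1$ and $\Theta''=0$.

Fix $p_0\in\mathcal{C}^s(\Gamma)$ and a non-degenerate table $p_*$. Let $\cN$ be the ball of radius $3r$ around $p_*$, with $r$ small. Take $\Lambda$ so small that $\|\sum t_iu_i\|_{\mathcal{C}^s}<r$ on $\Lambda$. Let $\Omega$ be the event $\|p_0+\omega-p_*\|_{\mathcal{C}^s}<r$. On $\Omega$, all quantities refer to the table $p=p_0+\omega$.

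\begin{prop}\label{prop:grazing}
If $r$ and $\Lambda$ are small enough, there is $c_2>0$ such that, for every $\lambda\in\Lambda$ and $0\le k\le n$,
\[
\PP\Big(\Omega\cap\big\{|\cG_{n,k}[\bar g,\bar f]|>Ce^{-c_2n}\big\}\Big)\le C\exp(-e^{c_2n}).
\]
\end{prop}

Before proving this, we check that non-degeneracy is typical, and that it prevents tangent trajectories from returning often to their point of contact.

\begin{lemma}\label{lem:nondeg}
Almost every table is non-degenerate.
\end{lemma}

\begin{proof}
Fix the scatterers and the orientation. Per unit of $\dd\theta$, the beam of tangent rays starts with width $\mathsf w=0$ and angular opening $\mathsf a=1$. A flight replaces $\mathsf w$ by $\mathsf w+\tau\mathsf a$, and the $j$th reflection replaces $\mathsf a$ by $\mathsf a+2\mathsf w/(R(\theta_j)y_j)$. At the end, $|\Theta'|=\mathsf w/(R(\theta_m)y_m)$. So $|\Theta'|$ is non-increasing in each radius of curvature, and has a negative derivative in the last one.

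Add $\epsilon u$ to the support function. The first-order changes of the $\theta_j$, the $y_j$ and the flight lengths involve only $u$ and $u'$. Hence
\[
\partial_\epsilon\log|\Theta'|=-\sum_{j=1}^m\beta_j\,u''(\theta_j)+O(\|u\|_{\mathcal{C}^1}),\qquad\beta_j\ge0,\quad\beta_m>0 .
\]
At every scale there is an arc $I$ with $|\zeta_I''(\theta_m)|\ge c|I|^{-2}$, while $\|\zeta_I\|_{\mathcal{C}^1}\le C|I|^{-1}$. At small scales, the support of $\zeta_I$ contains no $\theta_j$ different from $\theta_m$. So, for every table and every $\theta$, there is $I$ with $\partial_{\epsilon_I}\log|\Theta'|\ne0$.

Now fix $I$ and all the other coefficients. The pairs $(\theta,\epsilon_I)$ with $|\Theta'|=1$ and $\partial_{\epsilon_I}\log|\Theta'|\ne0$ form a one-dimensional $\mathcal{C}^1$ manifold. On it, the points with $\Theta''=0$ are the critical points of the projection to $\epsilon_I$. By Sard's theorem, they occur for a null set of $\epsilon_I$. We conclude by Fubini's theorem and a countable union over $I$, the scatterers and the orientation.
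\end{proof}

In the next lemma, points on different circles of $\Gamma$ are at infinite distance.

\begin{lemma}\label{lem:return}
If $r$ and the field are small enough, then for all tables in $\cN$, all $m\ge1$ and $0<\eta<1$, the set of $\xi=(\theta,\pm\pi/2)$ such that $|\theta_m-\theta|\le\eta$ has length at most $C\eta^{1/2}$. Here $\theta_m$ is the coordinate of $T^m\xi$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:known}(i), there is $m_0$ such that $|\dd\theta_m/\dd\theta|\ge2$ for $m>m_0$. For these $m$, the image of our set meets each smooth component of $T^m(\partial M)$ in a set of length $O(\eta)$. Proposition \ref{prop:known}(ii) applies.

For $m\le m_0$, the map $T^m$ has a bounded number of intervals of smoothness in $\partial M$. On each of them $\theta_m=\Theta(\theta)$, for one of finitely many sequences of scatterers. Since $|\Theta'|\ge c/(y_1\cdots y_m)$, the $y_j$ are bounded below wherever $|\Theta'|\le2$. Near such points $\Theta$ is bounded in $\mathcal{C}^3$, and depends continuously in $\mathcal{C}^2$ on the table and the field. By compactness and the non-degeneracy of $p_*$, we get $|\Theta'-1|+|\Theta''|\ge c$ when $r$ and the field are small.

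For small $\eta$, the set $\{|\Theta'-1|\le\eta^{1/2}\}$ is therefore a bounded number of intervals, of length $O(\eta^{1/2})$. On each remaining interval $|\Theta'-1|>\eta^{1/2}$, so the set $\{|\Theta-\theta|\le\eta\}$ has length $O(\eta^{1/2})$ there.
\end{proof}

By time reversal, this lemma and Proposition \ref{prop:known}(ii) also apply to the collisions that precede the contact.

\begin{proof}[Proof of Proposition \ref{prop:grazing}]
We may assume that $n$ is large. Choose a dyadic length $\varrho$ within a factor $2$ of $e^{-c_1n/(2s+4)}$. Let $\mathcal I$ be the set of dyadic arcs of length $\varrho$, which has $O(1/\varrho)$ elements. Condition on the coefficients $\epsilon_I$ with $I\notin\mathcal I$, and write $\EE$ for the expectation over the others.

The remaining coefficients parametrize a cube of tables, of $\mathcal{C}^s$-diameter $O(\varrho)$. We only need to consider cubes that meet $\Omega$. These lie in $\cN$, also after adding $\sum t_iu_i$.

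Let $g^\circ$ and $f^\circ$ be $g$ and $f$ centred with respect to one fixed table of the cube. By Lemma \ref{lem:means}, they differ from $\bar g$ and $\bar f$ by constants of size $O(\varrho^c)$, on the whole cube. Put
\[
X=\int_{\partial M}Y\,\dd\theta,\qquad Y=g_0^\circ f_n^\circ\,\dot h\,w .
\]
Then $|Y|\le Ce^{\delta n}$ and
\begin{equation}\label{eq:X}
Z\,\cG_{n,k}[\bar g,\bar f]=X+O(e^{\delta n}\varrho^c).
\end{equation}

We will use the following observation twice. Decreasing $\epsilon_I$ shrinks the translates of one body, and leaves their boundaries unchanged outside the support of $\zeta_I$. So a piece of trajectory with no collision in this support is still a trajectory after $\epsilon_I$ is decreased. The matrix $H$ and the numbers $\dot\theta_j$ are also unchanged, since they depend on the table only near the collisions.

\emph{The mean of $X$.} Fix $I\in\mathcal I$ and the other coefficients. Call the table with $\epsilon_I=0$ the reference table. Since $\zeta_I=1$ near $I$, the boundary over $I$ for a general $\epsilon_I$ is the parallel curve at distance $\epsilon_I\varrho^{s+1}$ from the reference boundary. So the trajectory tangent to it at $\xi=(\theta,\pm\pi/2)$, with $\theta\in I$, is the one with coordinates $(\xi,h)$ in the reference table, where $h=\epsilon_I\varrho^{s+1}$.

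Let $Y_I(\xi,h)=g^\circ_0f^\circ_n\dot hw$, computed in the reference table. Suppose that none of the collisions $0,\dots,n+1$ of the tangent trajectory lies within $5\varrho$ of $\theta$. Then none lies in the support of $\zeta_I$, and we claim that
\[
Y(\xi)=Y_I(\xi,\epsilon_I\varrho^{s+1}).
\]
Indeed, the two orbits agree by the observation above. The two distance functions $h$ differ by the constant $\epsilon_I\varrho^{s+1}$, so the two values of $\dot h$ agree. The two values of $R+h$ agree, hence so do the weights $w$.

For every table of the cube, Lemma \ref{lem:return} shows that the exceptional $\xi$, for all $I$ together, have length at most $Cn\varrho^{1/2}$. Integrating first in $\epsilon_I$, we obtain
\[
\EE X=\sum_{I\in\mathcal I}\varrho^{-s-1}\,\EE\int_{I\times\{\pm\pi/2\}}\int_0^{\varrho^{s+1}}Y_I\,\dd h\,\dd\theta+O(ne^{\delta n}\varrho^{1/2}).
\]
In each term, recentre $g^\circ$ and $f^\circ$ with respect to the reference table. This changes the whole sum by $O(e^{\delta n}\varrho^c)$. Proposition \ref{prop:regular}(ii) then gives
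\begin{equation}\label{eq:mean}
|\EE X|\le C\varrho^{-s-2}e^{-c_1n}+Ce^{\delta n}\big(\varrho^c+n\varrho^{1/2}\big).
\end{equation}

\emph{The fluctuations of $X$.} Compare two tables of the cube that differ only in $\epsilon_I$. By the same observation, $Y(\xi)$ takes the same value in both, unless the contact point or one of the $n+2$ collisions, in the table with the larger coefficient, lies in the support of $\zeta_I$. This support is an arc of length at most $5\varrho$, and the curves $T^m(\partial M)$ have bounded slope. By Proposition \ref{prop:known}(ii), the exceptional $\xi$ have length at most $Cn\varrho^{2/3}$. So $X$ changes by at most
\[
b=Cne^{\delta n}\varrho^{2/3}.
\]

McDiarmid's inequality \cite{McD89} states that a function of $\#\mathcal I$ independent variables, each of which can change it by at most $b$, deviates from its mean by more than $u$ with probability at most $2\exp(-2u^2/(b^2\,\#\mathcal I))$. With $u=\varrho^{1/12}$, we get
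\begin{equation}\label{eq:conc}
\PP\big(|X-\EE X|>\varrho^{1/12}\big)\le2\exp\big(-c\,n^{-2}e^{-2\delta n}\varrho^{-1/6}\big).
\end{equation}

By the choice of $\varrho$, the first term in \eqref{eq:mean} is $O(e^{-c_1n/2})$. When $\delta$ is small compared with $c_1/(2s+4)$, the proposition follows from \eqref{eq:X}, \eqref{eq:mean} and \eqref{eq:conc}.
\end{proof}

\section{Convergence of the response formula}\label{sec:convergence}

We can now put the two contributions together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $\mathcal{C}^s(\Gamma)$ is separable. So countably many balls, with centre $p_*$ and radius $r$ as in Proposition \ref{prop:grazing}, cover the non-degenerate tables. By Lemma \ref{lem:nondeg}, it is enough to prove the conclusion almost surely on one event $\Omega$.

We have $K_n[g,f]=S_n[g,f]-\nu(g)S_n[1,f]$ and $\nu(g)=S_0[g,1]$. By Proposition \ref{prop:formula}, the function $K_n$ is $\mathcal{C}^1$, with
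\begin{equation}\label{eq:crude}
|\partial K_n|\le C(n+1)e^{\delta n},\qquad|\partial K_n(\lambda)-\partial K_n(\lambda')|\le C^{n+1}|\lambda-\lambda'|^c .
\end{equation}
Since $\cD_n[\bar g,1]=\partial(\nu(g))$, bilinearity gives
\[
\partial K_n=\cD_n[\bar g,\bar f]+\partial(\nu(g))\,\big(\mu(f)-\nu(f\circ T^n)\big).
\]
The last term is exponentially small by Lemma \ref{lem:means}. By Propositions \ref{prop:regular}(i) and \ref{prop:grazing}, there is therefore $c_3>0$ such that, for each $\lambda\in\Lambda$,
\[
\PP\Big(\Omega\cap\big\{|\partial K_n(\lambda)|>Ce^{-c_3n}\big\}\Big)\le C(n+1)\exp(-e^{c_2n}).
\]

By \eqref{eq:crude}, there is a net in $\Lambda$, with at most $C^{n+1}$ points, whose values determine $\partial K_n$ up to $e^{-n}$. Take a union bound over this net and over the components of $\lambda$. On the exceptional event, use the first bound in \eqref{eq:crude}. Removing the normalization of the observables, we obtain $c_4>0$ such that
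\begin{equation}\label{eq:expect}
\int_\Omega\sup_\Lambda|\partial_\lambda K_n[g,f]|\,\dd\PP\le Ce^{-c_4n}\|G\|_{\mathcal{C}^2}\|F\|_{\mathcal{C}^2},
\end{equation}
where $G$ and $F$ are the functions that define $g$ and $f$.

Next we find one null set that works for all observables. Only a bounded range of $q'-q$ and $\lambda$ matters. So $F$ and $G$ may be regarded as smooth functions of $(q,q'-q,\lambda)$ on a torus of dimension $d+6$. Let $(e_a)$ be the trigonometric basis of this torus, normalized in $\mathcal{C}^2$, and put $\pi_a=(1+|a|)^{-d-7}$. By \eqref{eq:expect}, almost surely on $\Omega$,
\[
\sum_ne^{c_4n/2}\sum_{a,b}\pi_a\pi_b\sup_\Lambda|\partial_\lambda K_n[e_a,e_b]|<\infty .
\]
The coefficients of a smooth function in this basis are $O(\pi_a)$. Hence, almost surely on $\Omega$, we have $\sup_\Lambda|\partial_\lambda K_n[g,f]|=O(e^{-c_4n/2})$ for all $f$ and $g$.

Interpolating with the H\"older bound in \eqref{eq:crude} shows that $\partial_\lambda K_n$ is exponentially small in $\mathcal{C}^\alpha(\Lambda)$, for small $\alpha>0$. With Lemma \ref{lem:means}, this proves \eqref{eq:main}.

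Finally, $\nu(f)=S_0[1,f]$ is $\mathcal{C}^{1+\alpha}$ by Proposition \ref{prop:formula}. So \eqref{eq:kawasaki} and \eqref{eq:main} show that $\nu(f\circ T^n)$ converges exponentially fast in $\mathcal{C}^{1+\alpha}(\Lambda)$. The limit is $\mu(f)$, which proves \eqref{eq:response}.
\end{proof}

\begin{remark}
The resulting formula is
\[
\partial\mu_\lambda(f)=\lim_{n\to\infty}\Big(\cR_n[1,f]+\sum_{k=0}^n\cG_{n,k}[1,f]\Big).
\]
Its integrands are obtained by solving tridiagonal systems with bounded inverse. No exponentially growing tangent vector appears in it.
\end{remark}

\section{Application to transport coefficients}\label{sec:transport}

We end by passing from the collision map to the flow.

\begin{proof}[Proof of Theorem \ref{thm:transport}]
Let $f_A$ be the integral of $A$ along a flight. Then $\hat\mu(A)=\mu(f_A)/\mu(\tau)$, and (i) follows from Theorem \ref{thm:main}.

For (ii), we have $J=\mu(\Delta)/\mu(\tau)$. The involution $\iota$ preserves $\nu$, and $\Delta\circ\iota\circ T=-\Delta$. So \eqref{eq:quasi} gives $\nu(\Delta)=-\nu(e^{-E\cdot\Delta}\Delta)$, that is, $\nu(\Delta)=\frac12K_0[g_*,\Delta]$. Write $g_*=E_1G_1+E_2G_2$, where
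\[
G_i=\Delta_i\int_0^1e^{-uE\cdot\Delta}\,\dd u
\]
is an observable. By \eqref{eq:kawasaki} and linearity, $J=\sigma E$ with
\[
\sigma_{ji}=\frac1{\mu(\tau)}\Big(\frac12K_0[G_i,\Delta_j]+\sum_{n\ge1}K_n[G_i,\Delta_j]\Big).
\]
This is $\mathcal{C}^{1+\alpha}$ by \eqref{eq:main}. The expansion of $J$ follows from Taylor's formula for $\sigma$ and from Theorem \ref{thm:ohm}.

For (iii), Theorem \ref{thm:ohm} gives $D=2\sigma(0,t)$ for the table with parameter $t$.
\end{proof}

\end{document}
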